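\documentclass{scrartcl}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{question}[lemma]{Question}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand\vek[1]{\mathbf{#1}}
\newcommand\RR{\mathcal{R}}
\newcommand\hi{\mathit{hi}}
\newcommand\lo{\mathit{lo}}

\title{Propagation Complete Encodings of Cardinality Constraints
with $O(n(\log\log k)^2)$ Clauses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The smallest published propagation complete CNF encodings of the constraint
``at most $k$ of $n$'' have $O(n\log k)$ clauses. They are based on
comparator networks, for which this size is optimal. We show that
$O(n(\log\log k)^2)$ clauses of length at most three are sufficient. The
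encoding is obtained from a monotone circuit of this size which computes the
$k$-th threshold function together with all $n$ pseudo-complements of the
$k$-th slice. In particular, majority has monotone circuits of size
$O(n(\log\log n)^2)$, and a slice function with a circuit of size $s$ has a
monotone circuit of size $2s+O(n(\log\log n)^2)$.
\end{abstract}

\section{Introduction}

A cardinality constraint restricts how many of $n$ boolean variables may be
true. Before such a constraint is passed to a SAT solver, it is replaced by a
formula in conjunctive normal form (CNF) with auxiliary variables. One usually
wants this encoding to be \emph{propagation complete} (PC), so that unit
propagation finds every input value forced by the values assigned so far. We
study how many clauses this takes.

For ``at most one'' the answer is $2n+\Theta(\sqrt n)$. The upper bound is due
to Chen~\cite{Chen} and the lower bound to Ku\v{c}era, Savick\'y, and
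Vorel~\cite{KSV}. For ``at most $k$'', a linear number of clauses is enough if
nothing is required of unit propagation~\cite{Sinz,KPS}. The PC encodings in
the literature are larger. The sequential counter~\cite{Sinz} has $O(nk)$
clauses, cardinality networks~\cite{ANOR} have $O(n\log^2k)$ clauses, and the
AKS sorting network~\cite{AKS} gives $O(n\log k)$. The last bound is quoted
in~\cite{KSV}, and the recent paper of Krapivin, Przybocki, and
Subercaseaux~\cite{KPS} still lists it as the best one for large $k$. Better
networks cannot improve it for $k\le n/2$. By a theorem of
Alekseev~\cite{Ale}, separating the $k$ largest of $n$ inputs from the others
takes at least $(n-k)\lceil\log_2(k+1)\rceil$ comparators.

Unit propagation is closely tied to monotone circuits~\cite{BKNW}, and the
same logarithm appears there. The threshold function $T^n_k$ has monotone
circuits of size $O(n\log k)$, see Kochol~\cite{Koc}, and
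Sergeev~\cite{Ser} obtained $2n\log_2k+o(n)$ for fixed $k$. Propagation asks
for more than a single threshold. For every variable, we have to recognize
whether $k$ of the \emph{other} variables are true. These $n$ functions are the
pseudo-complements which Berkowitz~\cite{Ber} used to remove negations from
circuits for slice functions. Valiant~\cite{Val} computed them with
$O(n\log^2n)$ gates, and Beals, Nishino, and Tanaka~\cite{BNT} with
$O(n\log n)$ gates.

We show that in all these problems the logarithm can be replaced by the square
of a double logarithm. The threshold function and all its pseudo-complements
have a monotone circuit of size $O(n(\log\log k)^2)$, and the constraints ``at
most $k$'' and ``exactly $k$'' have PC encodings of this size.

Selection networks of size $O(n\log\log n)$ which are correct on most inputs
were found by Leighton, Ma, and Suel~\cite{LMS}. Our circuit also exploits the
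concentration of random sums, and most of our work goes into treating the
exceptions exactly. Several other ingredients are known. We average counts as
in counting networks~\cite{AHS}, peel sets using unique neighbours as in
expander codes~\cite{SS}, round with shifted grids as in~\cite{HM}, and obtain
negations on a slice as in~\cite{Ber,BNT}. Hashing a few exceptional columns
into a small table also appears in the grid compression of~\cite{KPS}, where
the placement is guessed and the encoding is not PC.

The result is asymptotic. Its constants are far too large for use in a solver,
two lemmas rely on random choices, and we do not prove a matching lower bound.

Section~\ref{sec:results} states the results and outlines the proof.
Section~\ref{sec:aux} collects general tools. Section~\ref{sec:balanced}
reduces the computation of thresholds to a sequence of balancing stages, and
Section~\ref{sec:stage} constructs one stage. Section~\ref{sec:enc} derives the
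pseudo-complements and the encodings. Sections~\ref{sec:further}
and~\ref{sec:conclusion} contain questions and a summary.

\section{Definitions and Results}\label{sec:results}

Logarithms are binary. We write $|\vek x|$ for the sum of the entries of a
vector, $\|\vek x\|$ for its maximum norm, $a^+$ for $\max(a,0)$, and $[P]$ for
the truth value of $P$. The maximum of the empty set is $0$.

\subsection{Threshold Functions and Slices}

For $\vek x\in\{0,1\}^n$, let $T^n_k(\vek x)=[\,|\vek x|\ge k\,]$. The
\emph{pseudo-complements} of the $k$-th slice are the functions
\[
 T^n_{k,i}(\vek x)=[\,|\vek x|-x_i\ge k\,],\qquad i=1,\dots,n.
\]
If $|\vek x|=k$, then $T^n_{k,i}(\vek x)=\neg x_i$. A \emph{$k$-slice function}
is a boolean function which is $0$ for $|\vek x|<k$ and $1$ for $|\vek x|>k$.

\subsection{Propagation Complete Encoding}

We follow the terminology of~\cite{KSV}. The size of a CNF formula is its
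number of clauses.

\begin{definition}
A CNF formula $\varphi(\vek x,\vek y)$ is an \emph{encoding} of $f(\vek x)$ if
$f(\vek x)\equiv\exists\vek y\,\varphi(\vek x,\vek y)$. It is a \emph{PC
encoding} if, in addition, the following holds for every conjunction $\alpha$
of literals on $\vek x$ and every literal $\ell$ on $\vek x$: if
$f\wedge\alpha\models\ell$, then unit propagation on $\varphi\wedge\alpha$
derives $\ell$ or the empty clause.
\end{definition}

\subsection{Monotone Circuits and Unary Numbers}\label{sub:unary}

A \emph{monotone circuit} consists of binary AND and OR gates and may use the
constants $0$ and $1$. Its size is the number of gates. A \emph{number of range
$h$} is an integer $a\in\{0,\dots,h\}$ represented by the $h$ wires
$[a\ge1],\dots,[a\ge h]$. We use three operations without further comment.
\begin{enumerate}[label=(U\arabic*)]
\item The minimum or maximum of two numbers of range $h$ takes $h$ gates.
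\item Applying a fixed nondecreasing function to a number takes no gates,
since each output wire is an input wire or a constant.
\item Counting the ones on $h$ arbitrary wires takes $O(h\log h)$ gates, since
there is a sorting network with $O(h\log h)$ comparators~\cite{AKS}. This is
also the cost of adding numbers of total range $h$.
\end{enumerate}
To \emph{deal} a number $a$ of range $dh$ into $d$ parts means to form the
numbers $\lfloor(a+i)/d\rfloor$ for $0\le i<d$. This takes no gates. The parts
have range $h$, their sum is $a$, and each is $\lfloor a/d\rfloor$ or
$\lceil a/d\rceil$.

Exchanging AND with OR and $0$ with $1$ gives the \emph{dual} circuit. It
computes the complemented outputs of the original circuit on the complemented
inputs. The complement of a number $a$ of range $h$, with its wires listed in
reverse, is $h-a$.

\subsection{The Main Result}

\begin{theorem}\label{thm:main}
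Let $1\le k<n$ and $s(n,k)=n\,\bigl(\log\log(\min(k,n-k)+4)\bigr)^2$.
\begin{enumerate}
\item The functions $T^n_k$, $T^n_{k+1}$, and $T^n_{k,1},\dots,T^n_{k,n}$ are
computed by a single monotone circuit of size $O(s(n,k))$.
\item The constraints $|\vek x|\le k$, $|\vek x|\ge k$, and $|\vek x|=k$ have
PC encodings of size $O(s(n,k))$ with at most three literals in a clause.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:slice}
A $k$-slice function computed by a circuit with $s$ gates AND, OR, and NOT has
a monotone circuit of size $2s+O(s(n,k))$.
\end{corollary}

\begin{proof}
We use the argument of~\cite{Ber}. Move the negations to the inputs, which at
most doubles the size, and replace $\neg x_i$ by $T^n_{k,i}$. The resulting
function $g$ is correct for $|\vek x|=k$, so $(g\wedge T^n_k)\vee T^n_{k+1}$ is
correct everywhere.
\end{proof}

Theorem~\ref{thm:main} is derived in Section~\ref{sec:enc} from the following
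statement, whose proof occupies most of the paper.

\begin{theorem}\label{thm:window}
Let $n\ge4$, $0\le k_1<k_2\le n$, and $k_2-k_1\le n/\log n$. Then the functions
$T^n_k$ with $k_1<k\le k_2$ are computed by a single monotone circuit of size
$O(n(\log\log n)^2)$.
\end{theorem}

Here is an outline. We represent $|\vek x|$ as a sum of numbers of
polylogarithmic range, called columns. If all columns are nearly equal, only a
narrow band of their wires matters for a given threshold, and we can afford to
sort that band. We make the columns nearly equal within larger and larger
clusters. A stage raises the size of the clusters from $M$ to
$M^{1+\Omega(1)}$ with $O(n\log\log n)$ gates, so $O(\log\log n)$ stages
suffice.

A stage averages small teams of columns taken from different clusters. All but
a few teams end up close to the common mean. The exceptional teams are clipped,
and the clipped amount has to be counted exactly by a monotone circuit. This
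causes two difficulties.

First, the exceptional columns have to be copied to a small table, although
their positions depend on the input. An entry of the table is the maximum of
several columns, and we add a priority to each column so that the desired one
attains the maximum. Small priorities suffice because the columns of a cluster
are already nearly equal. We keep small blocks more accurately balanced than
large ones, which limits the loss of accuracy to a constant factor per stage.

Second, the clipped amount decreases when the clipping level rises. We
therefore build the clipping levels from a small reserve of the input ones, and
count this reserve together with the clipped amount. Different exceptional
teams depend on disjoint parts of the reserve, which makes the total monotone.

\section{Known and Auxiliary Results}\label{sec:aux}

\subsection{Negation on a Slice}

A \emph{$k$-inverter} is a monotone circuit which outputs
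$\neg x_1,\dots,\neg x_n$ whenever $|\vek x|=k$.

\begin{lemma}[see~\cite{BNT}]\label{lem:reverse}
If the negations of the outputs of a comparator network are available, then the
negations of its inputs are obtained with four more monotone gates per
comparator. In particular, there is a $k$-inverter of size $O(n\log n)$.
\end{lemma}

\begin{proof}
Go through the comparators backwards and use
$\neg a=\neg(a\vee b)\vee(b\wedge\neg(a\wedge b))$. For $|\vek x|=k$, the
outputs of a sorting network are known constants.
\end{proof}

\subsection{Register Systems}

\begin{definition}
A \emph{register system} on a finite set $X$ is a family of nonempty subsets of
$X$, called \emph{registers}, which covers $X$. Every register $v$ has a
positive integer \emph{gap} $g_v$. Given a vector $\sigma$ of nonnegative
integers indexed by $X$, an element $e$ \emph{wins} a register $v\ni e$ if
\[
 \sigma_e\ge g_v+\max_{f\in v\setminus\{e\}}\sigma_f .
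\]
A \emph{schedule of length $\Lambda$} for $E\subseteq X$ is such a vector with
entries at most $\Lambda$, which is zero outside $E$, and under which every
element of $E$ wins some register.
\end{definition}

If $E$ has a schedule of length $\Lambda$, then so does each subset of $E$. Our
first system comes from a standard expansion argument.

\begin{lemma}\label{lem:expander}
Let $\beta\ge1$ and $D\ge256$ be integers, $|X|\le D^\beta$, and
$d=8(\beta+1)$. For every gap $g$, there is a system on $X$ with at most $dD^2$
registers, all of gap $g$, in which each element lies in $d$ registers and each
set of at most $D$ elements has a schedule of length $g(1+\log D)$.
\end{lemma}

\begin{proof}
Choose $d$ independent random functions $X\to\{1,\dots,D^2\}$ and take their
nonempty fibres as registers. Fix a set $E$ of size $x$, where $1\le x\le D$.
Call $e\in E$ \emph{free} if some register meets $E$ exactly in $e$.

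Expose the $dx$ values on $E$ one by one. Each of them repeats an earlier value
of the same function with conditional probability at most $1/D$. If fewer than
$x/2$ elements are free, then each function has at least $x/4$ repetitions.
This has probability at most $2^{dx}D^{-dx/4}\le D^{-(\beta+1)x}$. There are at
most $D^{\beta x}$ sets of size $x$, and $\sum_{x\ge1}D^{-x}<1$. Hence we can
fix the functions so that in every set of at most $D$ elements at least half of
the elements are free.

Now remove the free elements of $E$ repeatedly. The set is exhausted in at most
$1+\log D$ rounds. Assign the value $g\ell$ to the elements removed in round
$\ell$. Each of them wins the register which made it free.
\end{proof}

The next construction squares the ground set and doubles the length of the
schedules, up to an additive term.

\begin{lemma}\label{lem:square}
Let $w\le q$ be powers of two, and let $\mathcal S$ be a system on
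$\mathbb F_q$ in which every set of at most $D$ elements has a schedule of
length $\Lambda$. Put a copy of $\mathcal S$ on each row
$\{i\}\times\mathbb F_q$ of $\mathbb F_q^2$. For every $g\ge1$, one can add a
partition of $\mathbb F_q^2$ into registers of size $w$ and gap $g$ with the
following property. If at most $D/w$ rows contain more than $D$ elements of
$E$, then $E$ has a schedule of length $2\Lambda+g$. In particular, this holds
if $|E|\le D^2/w$.
\end{lemma}

\begin{proof}
Let $V$ be an additive subgroup of $\mathbb F_q$ of size $w$. Put $V_0=V$ and
$V_j=jV$ for $j\ne0$. The new registers are the sets $(i+V_j)\times\{j\}$. A
nonzero element of $\mathbb F_q$ lies in $V_j$ for at most $w$ values of $j$.
Hence at most $w$ new registers meet two given distinct rows.

Call a row \emph{heavy} if it contains more than $D$ elements of $E$. In every
other row, use a schedule of length $\Lambda$ from $\mathcal S$. In a heavy
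row, let $E'$ consist of those elements of $E$ whose new register meets another
heavy row. Then $|E'|\le w\cdot D/w=D$, so $E'$ has a schedule $\sigma'$ of
length $\Lambda$ within the row. Assign $\Lambda+g+\sigma'_e$ to every element
$e$ of $E$ in this row. The elements of $E'$ win the same registers as under
$\sigma'$. The others win their new registers, whose remaining members have
values at most $\Lambda$.
\end{proof}

\subsection{Priorities}

A schedule need not depend monotonically on the set $E$, so we use a substitute
which does. Given a register system and \emph{caps} $c\in\{0,\dots,H\}^X$, let
\[
 \Phi_c(\rho)_e=\min\Bigl\{c_e,\ \min_{v\ni e}\Bigl(g_v+
 \max_{f\in v\setminus\{e\}}\rho_f\Bigr)\Bigr\}.
\]
The map $\Phi_c$ is monotone and bounded by $c$. Its iterates starting from
zero therefore reach a fixed point within $H|X|$ steps. We denote this fixed
point by $\pi(c)$ and call its entries \emph{priorities}. They are computed
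from the caps and the constant $0$ by polynomially many minima, maxima, and
additions of constants.

\begin{lemma}\label{lem:priority}
The priorities satisfy $0\le\pi(c)\le c$ and have the following properties.
\begin{enumerate}[label=(\alph*)]
\item If $\|c-c'\|\le1$, then $\|\pi(c)-\pi(c')\|\le1$.
\item Let $\theta\ge0$ be an integer such that $\{e\mid c_e>\theta\}$ has a
schedule of length $\Lambda$. Then every $e$ with $c_e>\theta+\Lambda$ wins a
register under $\pi(c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By induction on the iterates, every $\rho\ge0$ with $\Phi_c(\rho)\le\rho$
satisfies $\pi(c)\le\rho$. For~(a), apply this to $\rho=\pi(c')+1$ and use
symmetry. For~(b), apply it to $\rho=\theta+\sigma$, where $\sigma$ is the
schedule. The inequality $\Phi_c(\rho)_e\le\rho_e$ holds by the cap if
$c_e\le\theta$, and by the register won by $e$ otherwise. Thus
$\pi(c)\le\theta+\Lambda$. If $c_e>\theta+\Lambda$, the minimum in the fixed
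point equation for $e$ is attained at a register, and $e$ wins it.
\end{proof}

\subsection{Removing Negations From a Robust Computation}

The following lemma allows a monotone circuit to be steered by an arbitrary
computation on a vector $\vek p$. The outcome has to be insensitive to small
errors in $\vek p$, and it is delivered only as a summand added to a large
number $Q$ which grows with $|\vek p|$.

\begin{lemma}\label{lem:robust}
Let $\nu,h,W\ge2$. Let $\mathcal D(\vek z,\vek y)$ be a circuit with $W$
outputs, where $\vek z$ consists of $\nu$ numbers of range $h$, and negations
are applied only to wires which do not depend on $\vek y$. Then there is a
monotone circuit of size $(\nu h)^{O(1)}(|\mathcal D|+W\log W)$ with the
following property. Its inputs are $\vek y$, a vector $\vek p$ of $\nu$ numbers
of range $h$, and a number $Q$ of range $W\nu h$. If
\begin{equation}\label{eq:guard}
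 W|\vek p|\le Q\le W(|\vek p|+\nu)
\end{equation}
and $\mathcal D(\vek z,\vek y)$ is the same number $G$ for all $\vek z$ with
$\|\vek z-\vek p\|\le\nu^2$, then its output is $Q+G$.
\end{lemma}

\begin{proof}
By De Morgan's laws, we may assume that $\mathcal D$ is a monotone circuit in
$\vek y$, the wires of $\vek z$, and their negations. Let $\eta=\nu^2+1$. Fix
$\omega\in\{0,\dots,\nu h+\nu\}$ and a residue class modulo $\eta$. For each
$i$ and each $\alpha$ in this class with $-\eta<\alpha\le h$, compute the test
\[
 [\,p_i\ge\alpha\,]\wedge
 \Bigl[\,\sum_{j\ne i}p_j>\omega-\alpha-\eta\,\Bigr].
\]
A passing test proposes the value $z_i=\alpha^+$. Compute each wire of
$\vek z$, and also its negation, as the OR of the tests whose proposal makes it
true. Feed these wires to a copy of $\mathcal D$. Conjoin its outputs with the
condition that some test passes for every $i$. Then take the wirewise OR over
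all residue classes, and let $G_\omega\le W$ be the number of ones in the
result. The circuit outputs
\begin{equation}\label{eq:robust}
 \max_\omega\,\bigl(\min(Q,W\omega)+G_\omega\bigr),
\end{equation}
and it has the stated size.

If $\omega<|\vek p|$, the term in~\eqref{eq:robust} is at most
$W\omega+W\le Q$. If $\omega\ge|\vek p|$, a passing test implies
$\alpha\le p_i<\alpha+\eta$. Hence in each class at most one test passes for
each $i$, and its proposal is within $\nu^2$ of $p_i$. It follows that
$G_\omega\in\{0,G\}$. So no term exceeds $Q+G$.

Finally, let $\omega=|\vek p|+\nu$. Now a test passes if and only if
$0\le p_i-\alpha<\eta-\nu$. For each $i$, only $\nu$ classes have no passing
test. Since $\eta>\nu^2$, some class has a passing test for every $i$. Thus
$G_\omega=G$, and by~\eqref{eq:guard} this term equals $Q+G$.
\end{proof}

\section{Reducing to Balanced Columns}\label{sec:balanced}

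In this section we derive Theorem~\ref{thm:window} from a statement about a
single stage. Let $C\ge16$ be an absolute integer constant, which is determined
in Section~\ref{sec:stage}. Here and in that section, $n$ is assumed to be
sufficiently large. Put $\lambda=\lceil\log n\rceil$. Let $m$ and $N$ be the
least powers of two such that $m\ge\lambda^{3C+2}$ and $Nm\ge n$, and let
\[
 w=m^3,\qquad r_t=w^{2^t}\quad(t\ge0).
\]
Note that $\log m=O(\log\log n)$ and $Nm<2n$.

The stages are governed by parameters $(M,\delta,t)$, initially
$(w^C,\lambda,0)$. A stage replaces $M$ by $\nu M$, where $\nu=\min(r_t,N/M)$,
and $\delta$ by $5\delta$. After every $C$ stages, $t$ increases by one. We stop
when $M=N$. At the start of every stage we have $r_t^C\le M<N$, which implies
$t+1\le\log\lambda$. The number $S$ of stages is therefore at most
$C\log\lambda$, and at all times
\begin{equation}\label{eq:delta}
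 5^t\lambda\text{ divides }\delta,\qquad
 \delta\le\lambda^{3C+1}\le m/\lambda .
\end{equation}

\subsection{Columns and the Reserve}

A \emph{column} is a number of range $m$. We maintain $N$ \emph{main columns}
$a_0,\dots,a_{N-1}$. For a power of two $\ell$, a \emph{block} of size $\ell$
is a set of indices $\{i\ell,\dots,(i+1)\ell-1\}$. The blocks of size $w^C$ are
called \emph{base blocks}. Besides its main columns, each base block owns $4S$
\emph{batches} of $w^C/m$ \emph{reserve columns}. Every stage uses four of the
batches. The total number of columns is $N'=N(1+4S/m)$.

Pad $\vek x$ with zeros to length $N'm$ and divide its wires equally among the
base blocks. Each base block counts its ones and deals them into its main and
reserve columns. This takes $O(n\log m)$ gates in total. For a base block $X$,
let $\mu(X)\in[0,m]$ be the mean of its columns at this moment. Each of them
differs from $\mu(X)$ by at most $1$. For a larger block $X$, let $\mu(X)$ be
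the mean of the values $\mu$ of its base blocks. For the block of size $N$, this
is $|\vek x|/N'$.

A batch of a larger block $X$ is the union of the corresponding batches of its
base blocks. It has $|X|/m$ columns, whose mean is within $1$ of $\mu(X)$. This
gives the following.

\begin{lemma}\label{lem:batch}
Let $\ell\le|X|/m$ be a power of two. Adding up a batch of $X$ and dealing the
sum into $|X|/(m\ell)$ parts takes $O(|X|\lambda)$ gates. The parts have range
$\ell m$, they differ by at most $1$, and each is within $2\ell$ of
$\ell\mu(X)$.
\end{lemma}

\begin{definition}\label{def:balanced}
The main columns are \emph{balanced} with parameters $(M,\delta,t)$ if they
satisfy the following conditions.
\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} We have $|a_j-\mu(X)|\le\delta$ for each block $X$ of size $M$
and each $j\in X$.
\item\label{B2} Columns in the same block of size $w^8$ differ by at most $1$.
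\item\label{B3} For $1\le i\le t+1$, columns in the same block of size $r_i^8$
differ by at most $2\delta/5^{t+1-i}$.
\end{enumerate}
\end{definition}

The next theorem describes one stage. Here and below, $\mathrm{const}$ denotes
an integer which does not depend on the input.

\begin{theorem}\label{thm:stage}
Consider a stage with parameters $(M,\delta,t)$ and a block $P$ of size
$\nu M$. There is a monotone circuit of size $O(|P|\,m\log m)$ which receives
the main columns and four batches of $P$, and outputs new main columns for $P$
and \emph{side numbers} of total range $O(|P|)$. If the main columns are
balanced, then the following holds.
\begin{enumerate}[label=(\alph*)]
\item The sum of the outputs equals the sum of the inputs plus
$\mathrm{const}$.
\item Each new column is within $5\delta$ of $\mu(P)$.
\item The new columns satisfy \ref{B2} and \ref{B3} with the same $\delta$
and $t$.
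\end{enumerate}
\end{theorem}

\subsection{Computing the Thresholds}

\begin{proof}[Proof of Theorem~\ref{thm:window}]
The initial columns are balanced, since $C\ge16$. In every stage, apply
Theorem~\ref{thm:stage} to all blocks of size $\nu M$, using four fresh
batches. The columns remain balanced with the new parameters. This is clear if
$t$ does not change. If $t$ increases to $t+1$, the bounds in \ref{B3} for
$i\le t+1$ stay the same, because $\delta$ is multiplied by $5$. The new case
$i=t+2$ follows from \ref{B1}, since $r_{t+2}^8\le r_{t+1}^C$. After the last
stage, we need only \ref{B1}. All stages together take
$O(SNm\log m)=O(n(\log\log n)^2)$ gates.

At the end, every main column is within $\delta\le m/\lambda$ of
$|\vek x|/N'$. Moreover,
\[
 |\vek x|=\sum_ja_j+\Sigma+\mathrm{const},
\]
where $\Sigma$ is the sum of all side numbers. Their total range is $O(SN)$.
Let $F(\vek x)$ be the right-hand side after replacing each $a_j$ by the nearest
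point of the interval
\[
 \bigl[\,\lfloor k_1/N'\rfloor-\delta,\ \lceil k_2/N'\rceil+\delta\,\bigr].
\]
Up to an additive constant, $F$ is the number of ones on
$O(k_2-k_1+N\delta+SN)=O(n/\log n)$ existing wires. It is therefore computed
with $O(n)$ more gates.

The function $F$ is monotone, and $F(\vek x)=|\vek x|$ whenever
$k_1\le|\vek x|\le k_2$. Hence $F(\vek x)\le k_1$ for $|\vek x|\le k_1$, and
$F(\vek x)\ge k_2$ for $|\vek x|\ge k_2$. Thus $T^n_k=[F\ge k]$ for all
$k_1<k\le k_2$.
\end{proof}

\section{A Circuit For One Stage}\label{sec:stage}

This section contains the proof of Theorem~\ref{thm:stage}. We use only that
the values $\mu$ lie in $[0,m]$, that each reserve column is within $1$ of the
value $\mu$ of its base block, and that the main columns are balanced. Put
\[
 r=r_t,\qquad U=r^{16},\qquad K=r^\gamma,\qquad J=M/K,\qquad
 C=\gamma(\gamma+1),
\]
where $\gamma\ge16$ is an absolute integer constant chosen at the end of
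Section~\ref{sub:ceiling}. Since $M\ge r^C$, the number $U$ divides both $K$
and $J$. We also have $\nu\le r$ and $m^3\le r\le n$.

The block $P$ consists of $\nu$ blocks $X_i$ of size $M$, where
$i\in\mathbb Z_\nu$. We call them \emph{clusters}. Each cluster consists of $K$
blocks of size $J$, called \emph{slots}. The columns of a slot have
\emph{positions} $j=0,\dots,J-1$.

\subsection{Teams}

We partition the $\nu K$ slots into sets of size $w$, called \emph{teams}. For
a team $\tau$, let $n_{\tau,i}$ be the number of its slots in $X_i$. Given a
real vector $\zeta\in[0,m]^\nu$, write
\[
 \zeta_\tau=\frac1w\sum_in_{\tau,i}\,\zeta_i,\qquad
 \bar\zeta=\frac1\nu\sum_i\zeta_i .
\]

\begin{lemma}\label{lem:teams}
The teams can be chosen so that for every $\zeta\in[0,m]^\nu$, at most $r^2$
teams satisfy $\zeta_\tau>\bar\zeta+2$, and these teams contain at most $r^2$
slots of each cluster.
\end{lemma}

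\begin{proof}
Choose $K/w$ independent uniform tuples in $\mathbb Z_\nu^w$. Each tuple has
$\nu$ translates, obtained by adding the same element to all its entries. Each
translate defines a team, which takes a fresh slot of $X_i$ for every
occurrence of $i$. The translates of one tuple use exactly $w$ slots of each
cluster, so we obtain a partition.

Fix an integer vector $\zeta$. Call a tuple \emph{bad} if one of its translates
has $\zeta_\tau\ge\bar\zeta+1$. By Hoeffding's inequality, this has probability
at most $\nu\exp(-2w/m^2)=\nu\exp(-2m)$. The probability that some integer
vector has $r$ bad tuples is thus at most
$(m+1)^r\bigl(K\nu\exp(-2m)\bigr)^r<1$. Fix a choice for which this does not
happen.

For a real vector $\zeta$, every team with $\zeta_\tau>\bar\zeta+2$ comes from
a tuple which is bad for $\lfloor\zeta\rfloor$. There are at most
$r\nu\le r^2$ such teams, and they use at most $rw\le r^2$ slots of each
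cluster.
\end{proof}

Let $A_{\tau,j}$ be the sum of the $w$ columns at position $j$ in the slots of
$\tau$. Computing all these sums takes $O(|P|\,m\log m)$ gates.

\subsection{Registers of a Cluster}

Write a position as $j=bU+j_0$, where $0\le j_0<U$. A \emph{cell} is a pair
$e=(\text{slot},j_0)$, and $a_{e,b}$ denotes the column at position $bU+j_0$ of
that slot. All values of $b$ will share one register system and one set of
priorities, which makes the cost of computing the priorities negligible.

\begin{lemma}\label{lem:cluster}
There is a register system on the $KU$ cells of a cluster with the following
properties.
\begin{enumerate}[label=(\roman*)]
\item Each cell lies in $O(\log m)$ registers, and there are $O(KU\log m/w)$
registers.
\item Each set of cells which meets at most $r^2$ slots has a schedule of
length $40\delta$.
\item If the columns are balanced, then $g_v\ge3|a_{e,b}-a_{f,b}|+2$ for every
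register $v$, all $e,f\in v$, and all $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal S_0$ be the system from Lemma~\ref{lem:expander} on $r_0^8=w^8$
elements with $D=w^2$ and gap $5$. It has $O(w^4)$ registers, and its schedules
have length $\Lambda_0=5(1+2\log w)\le\lambda$.

For $1\le i\le t+1$, obtain $\mathcal S_i$ from $\mathcal S_{i-1}$ by
Lemma~\ref{lem:square} with gap $8\delta/5^{t+1-i}$. This is an integer
by~\eqref{eq:delta}. We identify the ground set of $\mathcal S_i$ with a block
of size $r_i^8$, and its rows with the subblocks of size $r_{i-1}^8$. Since
$(wr_{i-1})^2/w=wr_i$, every set of at most $wr_i$ elements has a schedule in
$\mathcal S_i$ of length $\Lambda_i=2\Lambda_{i-1}+8\delta/5^{t+1-i}$. Hence
\[
 \Lambda_{t+1}\le2^{t+1}\lambda+8\delta\sum_{\ell\ge0}(2/5)^\ell\le16\delta .
\]
The system $\mathcal S_{t+1}$ has $U$ elements, and we place it on the cells of
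each slot.

Finally, split the slots into groups of $U$. In each group, apply
Lemma~\ref{lem:square} once more, with the slots as rows and with gap
$8\delta$. The lemma permits $wr_{t+1}/w=r^2$ arbitrary rows, and gives
schedules of length $2\cdot16\delta+8\delta$. This proves~(ii).

The system has $t+3=O(\log m)$ layers. Each layer has at most $KU/w$ registers
and covers every cell $O(1)$ times, which gives~(i). Property~(iii) follows
from \ref{B2} for the first layer, from \ref{B1} for the last one, and from
\ref{B3} for the others.
\end{proof}

\subsection{Clipping From Above}\label{sub:ceiling}

\begin{proposition}\label{prop:ceiling}
There is a monotone circuit of size $O(|P|\,m\log m)$ which receives the main
columns and two batches of $P$, and outputs numbers $\hi_{\tau,j}$ of range
$2wm$ and side numbers of total range $O(|P|)$. If the main columns are
balanced, then
\begin{enumerate}[label=(\roman*)]
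\item $\mu(P)\le\hi_{\tau,j}/w\le\mu(P)+4\delta+4$ for all $\tau,j$,
\item $|\hi_{\tau,j}-\hi_{\tau,j'}|\le1$ for all $\tau,j,j'$,
\item the sum of the side numbers equals the sum of the two batches plus
\[
 \sum_{\tau,j}(A_{\tau,j}-\hi_{\tau,j})^++\mathrm{const}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Put $u=r^4$, $h=um$, and $W=r^8J$. A \emph{profile} is a vector
$\vek z\in\{0,\dots,h\}^\nu$. We associate with it the vector
$\zeta=\vek z/u$. A team is \emph{marked} for $\vek z$ if
$\zeta_\tau>\bar\zeta+2$, and \emph{critical} for $\vek z$ if
$\zeta_\tau>\bar\zeta+\delta$.

\medskip\noindent\textbf{Step 1: Three register systems.}
In each of the following systems, an element has one or more associated teams.
It is called marked or critical if one of them is. We also specify a scale
$\kappa$, and a length $\Lambda$ such that for every profile the marked
elements have a schedule of length $\Lambda$.
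\begin{itemize}
\item $\RR^1$ is the union of the systems from Lemma~\ref{lem:cluster} over all
clusters. A cell is associated with the team of its slot. By
Lemma~\ref{lem:teams}, we can take $\Lambda=40\delta$. Put $\kappa=41$.
\item The elements of $\RR^2$ are the registers of $\RR^1$, each associated
with the teams of its cells. At most $\nu r^2U\cdot O(\log m)\le r^{20}$ of
them are marked. Use Lemma~\ref{lem:expander} with $D=r^{20}$ and gap $132m+2$.
There are at most $r^{41}$ registers, and $\Lambda=O(m\lambda)$. Put
$\kappa=m^2$.
\item The elements of $\RR^3$ are the teams themselves. Use
Lemma~\ref{lem:expander} with $D=r^2$ and gap $3$. There are at most $r^5$
registers, and $\Lambda\le3+6\lambda$. Put $\kappa=41$.
\end{itemize}
Since $\delta\ge\lambda$, all three cases satisfy $\kappa\le r$ and
$\kappa(\delta-2)\ge\Lambda+1$.

Give each element the cap $\lfloor\kappa\max_\tau\zeta_\tau\rfloor$, where
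$\tau$ runs over its associated teams. Denote the resulting priorities by
$\pi^1(\vek z)$, $\pi^2(\vek z)$, and $\pi^3(\vek z)$. They are at most
$\kappa m$, and they have monotone circuits of size $(rK)^{O(1)}$. For
$\ell=1,2,3$, we have the following.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} If $\|\vek z-\vek z'\|\le r^2+1$, then
$\|\pi^\ell(\vek z)-\pi^\ell(\vek z')\|\le1$.
\item\label{P2} Every element critical for $\vek z$ wins a register under
$\pi^\ell(\vek z)$.
\end{enumerate}
The first claim follows from Lemma~\ref{lem:priority}(a), since
$\kappa(r^2+1)\le u$. For the second, use Lemma~\ref{lem:priority}(b) with
$\theta=\lfloor\kappa(\bar\zeta+2)\rfloor$. An element with cap above $\theta$
is marked, and the cap of a critical element exceeds
$\kappa(\bar\zeta+\delta)-1\ge\theta+\Lambda$.

\medskip\noindent\textbf{Step 2: Dividing the reserve.}
Apply Lemma~\ref{lem:batch} with $\ell=u$ to the first batch of each cluster
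$X_i$. This gives $M/(mu)\ge r^{11}J$ parts of range $h$. Let $p_i$ be the value
of the first part, so that every part is $p_i$ or $p_i+1$. In each cluster,
allocate one part to every register $v$ of $\RR^3$. Together, the parts
allocated to $v$ form a profile $\vek p^v$ with $\|\vek p^v-\vek p\|\le1$. Take
$W$ further parts from each cluster and let $Q$ be the sum of all of them. Then
$Q$ satisfies~\eqref{eq:guard}.

Apply Lemma~\ref{lem:batch} with $\ell=Jw$ to the second batch of $P$. This
gives $\nu K/(mw)\ge r^5$ parts. Allocate a different part $L_v$ to every
register $v$ of $\RR^3$. The numbers $L_v$ differ by at most $1$, and each is
within $2Jw$ of $Jw\mu(P)$. This step takes $O(|P|\lambda)$ gates.

Call a profile $\vek z$ \emph{accurate} if $\|\vek z-\vek p\|\le\nu^2$. An
accurate profile satisfies
\begin{equation}\label{eq:accurate}
 |\zeta_i-\mu(X_i)|\le3\quad\text{for all }i.
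\end{equation}

\medskip\noindent\textbf{Step 3: Reading the critical columns.}
For all $b$, all $v\in\RR^1$, and all $v'\in\RR^2$, compute
\[
 R_{v,b}=\max_{e\in v}\bigl(3a_{e,b}+\pi^1_e(\vek p)\bigr),\qquad
 R'_{v',b}=\max_{v\in v'}\bigl(3R_{v,b}+\pi^2_v(\vek p)\bigr).
\]
The numbers $R_{v,b}$ have range $44m$. By Lemma~\ref{lem:cluster}(i), they
cost $O(m\log m)$ gates per main column, and there are $O(|P|\log m/w)$ of
them. The numbers $R'_{v',b}$ cost $O(m^3\log m)$ gates for each number
$R_{v,b}$. As $w=m^3$, this step takes $O(|P|\,m\log m)$ gates, not counting
the priorities.

Let $\vek z$ be accurate and let $e$ be a cell critical for $\vek z$. By
\ref{P2}, it wins a register $v$ under $\pi^1(\vek z)$. For every other
$f\in v$, \ref{P1} and Lemma~\ref{lem:cluster}(iii) give
\[
 \pi^1_e(\vek p)-\pi^1_f(\vek p)\ge g_v-2\ge3(a_{f,b}-a_{e,b}).
\]
Hence $R_{v,b}=3a_{e,b}+\pi^1_e(\vek p)$. The register $v$ is a critical
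element of $\RR^2$, so it wins some $v'$ under $\pi^2(\vek z)$. The gap of $v'$
is $3\cdot44m+2$, and the same argument gives
$R'_{v',b}=3R_{v,b}+\pi^2_v(\vek p)$. Using \ref{P1} again, we obtain
\begin{equation}\label{eq:read}
 R_{v,b}=\Bigl\lfloor\frac{R'_{v',b}+1-\pi^2_v(\vek z)}3\Bigr\rfloor,\qquad
 a_{e,b}=\Bigl\lfloor\frac{R_{v,b}+1-\pi^1_e(\vek z)}3\Bigr\rfloor .
\end{equation}
Thus $a_{e,b}$ is a nondecreasing function of $R'_{v',b}$, where both $v'$ and
the function are determined by $\vek z$ and $e$.

\medskip\noindent\textbf{Step 4: The clipping levels.}
For $v\in\RR^3$, let $\psi_v(\vek z)$ be the second largest of the values
$\pi^3_\tau(\vek z)$ with $\tau\in v$, counted with multiplicity. If $|v|=1$,
let it be $0$. Put
\[
 Z_v=L_v+\psi_v(\vek p^v)+4\delta Jw,\qquad H_\tau=\min_{v\ni\tau}Z_v .
\]
These are numbers of range $2Jwm$. Deal $H_\tau$ into $J$ parts and call them
$\hi_{\tau,j}$. Each team lies in $O(1)$ registers, so the minima take
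$O(|P|\,m)$ gates. Property~(ii) is immediate. Since
$0\le\psi_v\le41m\le Jw$, we have
\begin{equation}\label{eq:hi}
 \mu(P)+4\delta-3\le\hi_{\tau,j}/w\le\mu(P)+4\delta+4,
\end{equation}
which gives~(i).

Let $\vek z$ be accurate. If $\tau$ is not critical for $\vek z$, then
\ref{B1}, \eqref{eq:accurate}, and~\eqref{eq:hi} imply
\begin{equation}\label{eq:noncritical}
 A_{\tau,j}/w\le\zeta_\tau+\delta+3\le\mu(P)+2\delta+6\le\hi_{\tau,j}/w .
\end{equation}
If $\tau$ is critical, let $\mathcal N(\tau)$ be the set of registers
$v\ni\tau$ in which $\pi^3_\tau(\vek z)$ is strictly larger than the priority
of every other member. These sets are pairwise disjoint. We claim that
\begin{equation}\label{eq:private}
 H_\tau=\min_{v\in\mathcal N(\tau)}Z_v .
\end{equation}
By \ref{P2}, the team $\tau$ wins some $v_0$. Then $v_0\in\mathcal N(\tau)$ and
$\psi_{v_0}(\vek z)\le\pi^3_\tau(\vek z)-3$. A register $v\ni\tau$ outside
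$\mathcal N(\tau)$ has $\psi_v(\vek z)\ge\pi^3_\tau(\vek z)$. By \ref{P1},
passing from $\vek z$ to $\vek p^v$ and $\vek p^{v_0}$ changes each of these
two values of $\psi$ by at most $1$. Also, $L_v\ge L_{v_0}-1$. Hence
$Z_v\ge Z_{v_0}$, which proves~\eqref{eq:private}.

\medskip\noindent\textbf{Step 5: Counting the clipped amount.}
Consider the quantity
\[
 G=\sum_{v\in\RR^3}Z_v+\sum_{\tau,j}(A_{\tau,j}-\hi_{\tau,j})^+ .
\]
Let $\vek z$ be accurate, and let $\mathcal N$ be the union of the sets
$\mathcal N(\tau)$ over the critical teams. By~\eqref{eq:noncritical},
\eqref{eq:private}, and $\sum_j\hi_{\tau,j}=H_\tau$, we have
\begin{equation}\label{eq:G}
 G=\sum_{v\notin\mathcal N}Z_v+\sum_{\tau\text{ critical}}
 \Bigl(\,\max_{v_1\in\mathcal N(\tau)}
 \sum_{v\in\mathcal N(\tau)\setminus\{v_1\}}Z_v
 +\sum_j\max(A_{\tau,j},\hi_{\tau,j})\Bigr).
\end{equation}
There are at most $r^2$ critical teams, so $G\le(r^5+r^2)\cdot2Jwm\le W$.

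The formula~\eqref{eq:G} contains no subtraction. We evaluate it by a circuit
$\mathcal D(\vek z,\vek y)$, where $\vek y$ consists of the numbers $R'_{v',b}$
and $Z_v$. The first part of $\mathcal D$ depends only on $\vek z$ and may use
negations. It lists the critical teams. For each of them, it finds
$\mathcal N(\tau)$ and, for each of its cells, the registers and priorities
appearing in~\eqref{eq:read}. This is a polynomial time computation on tables of
size $(rK)^{O(1)}$, so it takes $(rK)^{O(1)}$ gates.

The second part is monotone in $\vek y$. It recovers the at most $r^2wJ$ columns
of the listed teams by~\eqref{eq:read}. For one column, this is a selection
among $r^{O(1)}$ pairs consisting of a register of $\RR^2$ and a nondecreasing
function. A selection is implemented by conjoining each candidate with a
control bit and taking the OR. The circuit then forms the sums $A_{\tau,j}$,
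obtains $H_\tau$ and $\hi_{\tau,j}$ from~\eqref{eq:private}, and
evaluates~\eqref{eq:G}. Control bits replace an unused operand by $0$ in a sum
or a maximum, and by its largest possible value in a minimum. All ranges are at
most $r^{O(1)}J$, and their logarithms are at most $r$. The second part
therefore has $r^{O(1)}J$ gates.

The output of $\mathcal D$ is $G$ for every accurate $\vek z$. By
Lemma~\ref{lem:robust}, a monotone circuit of size $r^{O(1)}J+(rK)^{O(1)}$
computes $Q+G$.

\medskip\noindent\textbf{Step 6: The side numbers.}
We still have to cancel the terms $\psi_v(\vek p^v)$ contained in $G$. We claim
that $h+|\vek z|-\psi_v(\vek z)$ has a monotone circuit of size $(rK)^{O(1)}$.
The function $\psi_v$ is computed from the caps and $0$ by minima, maxima, and
additions of the constant $3$. All intermediate values are at most
$41m+3\le h$. For each intermediate value $g$, compute $h+|\vek z|-g$ instead.
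Minima and maxima are then exchanged, and adding $3$ becomes subtracting $3$.
The constant $0$ becomes $h+|\vek z|$. For a cap, we have
\[
 |\vek z|-\lfloor41\zeta_\tau\rfloor
 =\Bigl\lceil\frac1{uw}\sum_i(uw-41n_{\tau,i})\,z_i\Bigr\rceil,
\]
and all the coefficients are nonnegative. This proves the claim.

The side numbers are $Q+G$, the numbers $h+|\vek p^v|-\psi_v(\vek p^v)$ for
$v\in\RR^3$, and the parts of the two batches which were not allocated in
Step~2. In their sum, the terms $\psi_v(\vek p^v)$ cancel and every part of the
two batches appears exactly once. This proves~(iii). Their total range is at
most twice that of the two batches, so it is $O(|P|)$.

\medskip\noindent\textbf{Size.}
Besides the $O(|P|\,m\log m)$ gates counted in Steps 2--4, we have used
$r^{O(1)}J+(rK)^{O(1)}$ gates. This covers all priorities, the numbers $Z_v$,
and Steps 5 and~6. The hidden exponents do not depend on $\gamma$. Indeed,
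apart from $K$ and $J$, the value of $\gamma$ enters these estimates only
through $m$ and through the constants $d$ from Lemma~\ref{lem:expander}, and
these are at most $r$ for large $n$. Choose $\gamma\ge16$ so that the bound is
at most $r^\gamma J+(rK)^\gamma$. This equals $M+r^C\le2M$.
\end{proof}

\subsection{Completing the Stage}

\begin{proof}[Proof of Theorem~\ref{thm:stage}]
Apply Proposition~\ref{prop:ceiling} with the first two batches. The assumptions
of this section are preserved if every column $a$ is replaced by $m-a$ and
$\mu$ by $m-\mu$. We can therefore use the dual circuit with the other two
batches. Let $\hi^*_{\tau,j}$ be the levels given by the proposition for the
complemented columns, and put $\lo_{\tau,j}=wm-\hi^*_{\tau,j}$. The dual circuit
outputs $\lo_{\tau,j}+wm$. We have
\[
 \mu(P)-4\delta-4\le\lo_{\tau,j}/w\le\mu(P),\qquad
 |\lo_{\tau,j}-\lo_{\tau,j'}|\le1 .
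\]
Its side numbers add up to the sum of its two batches minus
$\sum_{\tau,j}(\lo_{\tau,j}-A_{\tau,j})^+$, plus $\mathrm{const}$.

Compute
\[
 Y_{\tau,j}=\min\bigl(\max(A_{\tau,j},\lo_{\tau,j}),\hi_{\tau,j}\bigr).
\]
Since $\lo_{\tau,j}\le w\mu(P)\le\hi_{\tau,j}$, this is a number of range $wm$,
and
\[
 A_{\tau,j}=Y_{\tau,j}+(A_{\tau,j}-\hi_{\tau,j})^+
 -(\lo_{\tau,j}-A_{\tau,j})^+ .
\]
Deal $Y_{\tau,j}$ into $w$ columns, and put the $i$-th of them at position $j$
of the $i$-th slot of $\tau$. The last identity gives~(a). Every new column is
within $4\delta+5\le5\delta$ of $\mu(P)$, which gives~(b).

For~(c), note that the blocks in \ref{B2} and \ref{B3} have size at most $U$,
so each lies in a slot. Let $j,j'$ be positions in such a block, and let
$\Delta\ge1$ be the corresponding integer bound. The bound holds in every slot,
so $|A_{\tau,j}-A_{\tau,j'}|\le w\Delta$. The clipping levels at $j$ and $j'$
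differ by at most $1$. Hence $|Y_{\tau,j}-Y_{\tau,j'}|\le w\Delta$, and the
$i$-th parts of these two numbers differ by at most $\Delta$.
\end{proof}

\section{From Thresholds to Encodings}\label{sec:enc}

We first invert a slice. A small sample of the wires is negated by counting all
the other wires. The negated sample then lets us compress the rest.

\begin{proposition}\label{prop:inverter}
For $n\ge4$ and every $k$, there is a $k$-inverter on $n$ inputs of size
$O(n(\log\log n)^2)$.
\end{proposition}

\begin{proof}
We may assume that $n$ is large. Let $g=\lceil\log n\rceil$, and pad the input
with zeros so that $g^2$ divides $n$. Split the inputs into groups of size
$g^2$, and sort each group by the AKS network. This takes $O(n\log\log n)$
gates and gives numbers $c_b$ of range $g^2$. Write $c_b=gs_b+f_b$ with
$0\le f_b<g$. From now on, assume $|\vek x|=k$.

The numbers $s_b$ occupy $n/g$ of the sorted wires. The other sorted wires
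carry $k-\sum_bs_b$ ones, a value between $k-n/g$ and $k$. A bounded number of
applications of Theorem~\ref{thm:window} to these wires gives the number
$y=n/g-\sum_bs_b$ of range $n/g$. The $2n/g$ wires of $y$ and of the numbers
$s_b$ carry exactly $n/g$ ones. By Lemma~\ref{lem:reverse}, they can be negated
with $O(n)$ gates.

We can now compute the remainders with $O(n)$ gates as
\[
 [f_b\ge i]=\bigvee_{\ell}\,[s_b=\ell]\wedge[c_b\ge g\ell+i],
 \qquad 1\le i<g.
\]
Their total range is less than $n/g$. The number
\[
 y'=n/g-\sum_bf_b=n/g-k+g\sum_bs_b
\]
has range $n/g$, and it is a nondecreasing function of $\sum_bs_b$. So it takes
$O(n)$ gates. The wires of $y'$ and of the numbers $f_b$ again carry exactly
$n/g$ ones, and Lemma~\ref{lem:reverse} negates them with $O(n)$ gates.

For $0\le i<g$, we have
\[
 [c_b<g\ell+i]=[s_b<\ell]\vee\bigl([s_b\le\ell]\wedge[f_b<i]\bigr).
\]
This gives the negated outputs of all the sorting networks.
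Lemma~\ref{lem:reverse} turns them into the negated inputs with
$O(n\log\log n)$ gates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We treat the two parts in turn.
\begin{enumerate}
\item Duality exchanges the listed functions for $k$ with those for $n-k$, so
assume $k\le n/2$. It is enough to compute $T^n_k$, $T^n_{k+1}$, and the outputs
$\tilde x_i$ of a $k$-inverter, because
\[
 T^n_{k,i}=(\tilde x_i\wedge T^n_k)\vee T^n_{k+1}.
\]
Let $B=(k+4)^2$. If $n\le B$, use Theorem~\ref{thm:window} and
Proposition~\ref{prop:inverter} directly, the case $n<4$ being trivial.

Otherwise, pad $\vek x$ with zeros and split it into $O(n/B)$ groups
$\vek x_b$ of size $B$. Since $k+1\le B/\log B$, Theorem~\ref{thm:window} gives
$\min(|\vek x_b|,k+1)$ with $O(B(\log\log B)^2)$ gates. Compute all prefix and
suffix sums of these numbers, truncated at $k+1$. From them, obtain $T^n_k$,
$T^n_{k+1}$, and the numbers $o_b=\min(|\vek x|-|\vek x_b|,k+1)$. This takes
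$O(B)$ gates per group.

If $|\vek x|=k$, then the $B+k+1$ wires of $\vek x_b$ and $o_b$ carry exactly
$k$ ones. Proposition~\ref{prop:inverter} negates them with
$O(B(\log\log B)^2)$ gates. The total size is $O(s(n,k))$.

\item Take the circuit for the functions $T^n_{k,i}$ and eliminate its
constants. Introduce a variable for each gate. For $g=a\wedge b$, add the
clause $\neg a\vee\neg b\vee g$. For $g=a\vee b$, add $\neg a\vee g$ and
$\neg b\vee g$. For the output $t_i$ computing $T^n_{k,i}$, add
$\neg t_i\vee\neg x_i$.

If $|\vek x|\le k$, the true values of the gates satisfy all these clauses.
Suppose that a consistent partial assignment sets exactly the inputs in a set
$I$ to $1$. Unit propagation then derives every gate which is true on the
characteristic vector of $I$. If $|I|>k$, it derives $t_i$ for some $i\in I$,
and hence the empty clause. If $|I|=k$, it derives $t_i$ and then $\neg x_i$
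for all $i\notin I$. If $|I|<k$, the constraint forces no unassigned input.
Thus the formula is a PC encoding of $|\vek x|\le k$.

The constraint $|\vek x|\ge k$ is ``at most $n-k$'' on the negated inputs. For
$|\vek x|=k$, take the conjunction of the two encodings with disjoint auxiliary
variables. A partial assignment contradicts this constraint exactly when it has
more than $k$ ones or more than $n-k$ zeros. Otherwise, it forces an unassigned
input only if it has exactly $k$ ones or exactly $n-k$ zeros. Each of these
cases is handled by one of the two encodings.\qedhere
\end{enumerate}
\end{proof}

\section{Further Research}\label{sec:further}

The two factors $\log\log n$ have different sources. One is the number of
stages. The other is the cost per wire of adding unary numbers and of the
layers in Lemma~\ref{lem:cluster}. We do not see how to share the second cost
among the stages.

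\begin{question}
Does majority have monotone circuits of size $O(n(\log\log n)^{2-\varepsilon})$
for some $\varepsilon>0$?
\end{question}

Our encodings use only short clauses, and propagation in them follows an
acyclic circuit. A general encoding has neither restriction.

\begin{question}
Can a PC encoding of ``at most $k$'' be asymptotically smaller than every
monotone circuit for the pseudo-complements of the $k$-th slice?
\end{question}

It would also be useful to find a simpler construction which improves on
cardinality networks for instances of practical size.

\section{Conclusion}\label{sec:conclusion}

We have constructed PC encodings of ``at most $k$'' and ``exactly $k$'' with
$O(n(\log\log k)^2)$ clauses. For growing $k\le n/2$, they are asymptotically
smaller than every network which selects the $k$ largest inputs by comparators.
The same bound holds for monotone circuits computing the threshold function and
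all its pseudo-complements. It therefore also bounds the additive cost of
removing negations from a circuit for a $k$-slice function.

\end{document}
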